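\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{question}[Theorem]{Open question}
\newtheorem*{Assumption*}{Assumption (H)}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{\textbf{Regularity and classification of singular segments for the Monge--Amp\`ere equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study convex solutions of $\det D^2u=1$ in dimensions $n\ge3$ near a segment on which they are affine. We assume that the segment ends at isolated singularities of $u$, or that it reaches the boundary and the boundary values are steeper than the tangent cone of $u$. We prove that only two profiles occur. Either $u$ is asymptotic to Pogorelov's example, or its tangent cone is the support function of a uniformly convex $C^{2,\alpha}$ body and the next term is explicit. In dimensions three and four, this describes every singular edge of an entire solution with finitely many isolated singularities. We also classify, with no growth condition, the solutions in a slab that are infinite on the boundary except at one point of each side. The proofs show that a $k$-dimensional singular face is governed by the obstacle problem $\det D^2V=gV^k$ in $\R^{n-k}$.
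\end{abstract}

\section{Introduction}

Let $n\ge3$, write $X=(x,t)\in\R^{n-1}\times\R$, and let $\phi$ be the unique positive solution of
\[
-\phi''=\phi^{n-1}\quad\text{in }(-1,1),\qquad\phi(\pm1)=0.
\]
Pogorelov \cite{P} found that a convex solution of
\begin{equation}\label{MA}
\det D^2u=1
\end{equation}
need not be smooth. His example, continued to its maximal domain, is
\begin{equation}\label{pog}
u_P(x,t)=c_n\,\phi(t)^{\frac2n-1}|x|^{2-\frac2n},\qquad c_n^{-n}=\Big(2-\frac2n\Big)^{n-1}\Big(1-\frac2n\Big)^2.
\end{equation}
Caffarelli \cite{C1,C2,C3} proved that every singular point of a solution lies in a convex set of positive dimension on which $u$ is affine. This set has dimension $k<n/2$ and has no extreme point where the equation holds. Mooney \cite{M1} showed that the singular set is $\mathcal H^{n-1}$-null. Caffarelli--Yuan \cite{CY} constructed solutions that are less regular than $u_P$, including merely Lipschitz ones. These results bound the singular set and provide examples, but they do not describe a given solution near its singularities.

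Singular sets are also created by point masses, that is, in solutions of
\begin{equation}\label{masses}
\det D^2u=1+\sum_{i=1}^Ja_i\delta_{p_i}.
\end{equation}
For one mass, the Legendre transform of $u$ solves an obstacle problem with coincidence set $\partial u(p_1)$. The boundary of this set is uniformly convex and smooth, by Savin \cite{S}, G\'alvez--Jim\'enez--Mira \cite{GJM} and Huang--Tang--Wang \cite{HTW}. Entire solutions with several masses were studied by Jin--Xiong \cite{JX}. Mooney \cite{M2} discovered that the coincidence sets can collide, so that $u$ becomes singular along segments joining the masses. This gives polyhedral and Y-shaped singular sets, whose study is motivated by mirror symmetry; see also \cite{MR,RS,JTX2,JTX3}. To our knowledge, the form of $u$ along such an edge has not been determined.

A different obstacle problem,
\begin{equation}\label{obs}
\det D^2V=gV^q\chi_{\{V>0\}},\quad V\ge0\quad\text{in }N\subset\R^m,\qquad0\le q<m,
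\end{equation}
comes from the $L_p$ Minkowski problem. After the planar work of Daskalopoulos--Lee \cite{DL}, Jin--Tu--Xiong \cite{JTX} proved the regularity of its free boundary and classified the entire solutions with unbounded coincidence set. Jin--Mooney--Sen--Tu--Xiong \cite{JMSTX} recently completed the classification and described the isolated zeros.

In this paper, we show that \eqref{obs}, with $m=n-k$ and $q=k$, governs the $k$-dimensional singularities of the classical equation. The condition $q<m$ then becomes Caffarelli's bound $k<n/2$. For $k=1$ the link can be seen on examples. If $\det D^2V=V$ in $\R^{n-1}$, and $V^*$ is the Legendre transform of $V$, then
\begin{equation}\label{ansatz}
u(x,t)=\phi(t)\,V^*\big(x/\phi(t)\big)
\end{equation}
solves \eqref{MA} wherever it is smooth. We begin with a Liouville theorem, which is a converse.

\begin{Theorem}\label{T1}
Let $n\ge3$, and let $u$ be a convex solution of \eqref{MA} in $\R^{n-1}\times(-1,1)$. Suppose that each of the hyperplanes $\{t=\pm1\}$ contains exactly one point at which $\liminf u<\infty$. Then, after a volume preserving affine change of variables that keeps $t$, and after subtracting an affine function, $u$ is given by \eqref{ansatz}, where $V\ge0$ is a radial entire solution of $\det D^2V=V$. There are three cases:
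\begin{enumerate}
\item[(i)] $V>0$, and $u$ is smooth;
\item[(ii)] $\{V=0\}$ is a point, and $u=u_P$;
\item[(iii)] $\{V=0\}$ is a ball, and $u$ is merely Lipschitz along $\{x=0\}$.
\end{enumerate}
\end{Theorem}

We next turn to local solutions. Here we allow faces of any dimension $1\le k<n/2$, and write $X=(x,t)\in\R^{n-k}\times\R^k$. After a change of coordinates and the subtraction of a supporting affine function, the setting is the following.

\begin{Assumption*}
The set $\Omega\ni0$ is bounded, open and convex, and $u\in C(\overline\Omega)$ is convex and nonnegative. The set $F=\{u=0\}\cap\{x=0\}$ has dimension $k$ and contains $0$ in its relative interior, and $\det D^2u=f$ in $\Omega\setminus F$. Let
\[
K=\{y\in\R^{n-k}:\ u(x,t)\ge y\cdot x\text{ in }\overline\Omega\},\qquad h_K(x)=\max_{y\in K}y\cdot x.
\]
For some $\varepsilon>0$,
\begin{equation}\label{steep}
u(x,t)\ge h_K(x)+\varepsilon|x|\quad\text{on }\partial\Omega.
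\end{equation}
\end{Assumption*}

We have $\partial u=K\times\{0\}$ on the relative interior of $F$, so $K$ is compact and $h_K$ is the tangent cone of $u$ there. If $F$ is compactly contained in $\Omega$ and is a maximal convex set on which $u$ is affine, then $u>h_K$ outside $F$, and \eqref{steep} is automatic. This is the situation for \eqref{masses}. If $F$ reaches $\partial\Omega$, then \eqref{steep} says that the boundary values are steeper than the tangent cone.

\begin{Theorem}\label{T2}
Suppose that (H) holds and that $f$ is positive and H\"older continuous in $\overline\Omega$. Then the Legendre transform of $u(\cdot,0)$ has zero set $K$, and near $K$ it solves \eqref{obs} with $m=n-k$, $q=k$, and $g$ between two positive constants. Consequently, either $K=\{0\}$, or $K$ has interior points in $\R^{n-k}$ and $\partial K$ is strictly convex and $C^{1,\alpha}$.
\end{Theorem}

For segments, we determine the profile of the solution. This is our main result.

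\begin{Theorem}\label{T3}
Suppose that (H) holds with $f\equiv1$ and $F=\{0\}\times[-1,1]$. Put $r=|x|/\phi(t)$. There are $c,\alpha>0$ such that $u$ is smooth in $\{|t|<1,\ 0<r<c\}$, and one of the following holds, uniformly in this set.
\begin{enumerate}
\item[(i)] $K=\{0\}$, and for some matrix $T$ with $|\det T|=1$,
\[
u(x,t)=u_P(Tx,t)\big(1+O(r^\alpha)\big).
\]
\item[(ii)] $K$ is a uniformly convex body in $\R^{n-1}$ with $C^{2,\alpha}$ boundary, and
\[
u(x,t)=h_K(x)+\frac{2}{n-2}\sqrt{\frac{2\kappa(x/|x|)}{n}}\;\phi(t)^{1-\frac n2}\,|x|^{\frac n2}\big(1+O(r^\alpha)\big),
\]
where $\kappa(\theta)$ is the Gauss curvature of $\partial K$ at the point with outer normal $\theta$.
\end{enumerate}
\end{Theorem}

Thus the segment is an isolated singularity, and the dependence on $t$ is universal. If $u$ is differentiable along the segment, then it is Pogorelov's example to leading order.

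\begin{Corollary}\label{C4}
Let $u:\R^n\to\R$ be convex and solve \eqref{MA} outside a finite set $Z$. Suppose that $n\in\{3,4\}$, or that $n\ge3$ and $Z$ has two points. Then $u$ is smooth outside the union of $Z$ and finitely many segments with endpoints in $Z$. Along each segment, after an affine normalization, $u$ has one of the two expansions in Theorem \ref{T3}.
\end{Corollary}

We also find the order of contact of the two colliding coincidence sets. It shows that the smoothness proved in \cite{HTW} for one mass fails in case (ii); see Proposition \ref{vertex}.

\begin{Remark}
Both cases of Theorem \ref{T3} occur: restrict the solutions (ii) and (iii) of Theorem \ref{T1} to $\{|x|<\phi(t)\}$. Condition \eqref{steep} cannot be dropped. Restricting $u_P$ to a shorter piece of its axis and rescaling changes the dependence on $t$, and the examples of \cite{CY} have other exponents.
\end{Remark}

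\begin{question}
Does Theorem \ref{T3} have an analogue for faces of dimension $k\ge2$, which can occur when $n\ge5$? For these we prove only Theorem \ref{T2}.
\end{question}

The proofs use the partial Legendre transform $w(y,t)$ of $u$ in $x$. Each set $\{u<y\cdot x\}$ is a section of $u$ that has the whole face on its boundary. Classical interior estimates in these sections bound $g$. The main point is to show that $g$ is H\"older continuous up to the free boundary. For this we define a phase $\tau$ by $w_t/w=\phi'(\tau)/\phi(\tau)$, and find that $\tau-t$ solves an elliptic equation with no zeroth order term. This is in the spirit of the sliding method \cite{BN}. A barrier then shows that the variables separate at a power rate, and the results of \cite{JTX,JMSTX} can be applied.

Section \ref{S2} contains the reduction to \eqref{obs} and the proof of Theorem \ref{T2}. In Section \ref{S3} we prove estimates that hold up to the endpoints of a segment, and in Section \ref{S4} we separate the variables. Theorems \ref{T1} and \ref{T3} are proved in Section \ref{S5}. Section \ref{S6} treats point masses.

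\section{The reduction to the obstacle problem}\label{S2}

Equations are understood in the Aleksandrov sense. We write $a\approx b$ if $cb\le a\le Cb$. A convex function $u:\R^n\to(-\infty,\infty]$ is \emph{closed} if it is lower semicontinuous. Under (H), we extend $u$ by $+\infty$ outside $\overline\Omega$.

We first recall the classical interior theory; see \cite{P,C1,C2} or \cite{F}.

\begin{Lemma}\label{classical}
Let $0<\lambda\le f\le\Lambda$.
\begin{enumerate}
\item[(i)] If $U$ is convex and $\det D^2U\ge\lambda$ in a convex open set $O$, then $|O|\le C(\osc_OU)^{n/2}$.
\item[(ii)] Let $S$ be bounded, open and convex. Let $U\in C(\overline S)$ be convex, with $\det D^2U=f$ in $S$ and $U=0$ on $\partial S$, and put $h=-\min U$. Then $U$ is strictly convex and $|S|\approx h^{n/2}$. Suppose that an affine map $T$ takes $S$ to a set with inradius at least $c$ and diameter at most $C$, and put $\tilde U=h^{-1}U\circ T^{-1}$. For $\theta>0$, the set $\{\tilde U\le-\theta\}$ has distance at least $c_\theta$ from $\partial(TS)$. On this set $D^2\tilde U$ is continuous and $D^2\tilde U\approx I$, with constants depending on $\theta$ and on a H\"older norm of $f\circ T^{-1}$. If $f\equiv1$, all derivatives of $\tilde U$ are bounded there.
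\end{enumerate}
\end{Lemma}

The following results on \eqref{obs} will be used.

\begin{Theorem}\label{known}
Let $m\ge2$ and $0<q<m$. Let $V$ be a convex solution of \eqref{obs} in a convex open set $N$, with $g$ between two positive constants, and let $K=\{V=0\}$.
\begin{enumerate}
\item[(a)] \cite[Lemma 2.5]{JTX} If $0<V\le h$ in a convex open set $O$, then $|O|\le Ch^{(m-q)/2}$.
\item[(b)] \cite[Lemma 2.15, Proposition 2.18, Theorem 1.4]{JTX} If $K$ is nonempty and compact, then either $K$ is a point, or it has interior points and $\partial K$ is strictly convex and $C^{1,\alpha}$.
\item[(c)] \cite[Theorems 1.5 and 6.1]{JTX} In the second case of (b), suppose that $g$ is H\"older continuous, and put $\nu=\frac{m-q}{q+1}$. Then $\partial K$ is $C^{2,\alpha}$ and uniformly convex, and $V\approx\dist(\cdot,K)^{\frac{m+1}{m-q}}$ near $K$. For small $r$ and $|\theta|=1$, we have $V^*(r\theta)-rh_K(\theta)\approx r^{\nu+1}$, and $V^*(r\theta)/r$ is a $C^{2,\alpha}$ function of $(\theta,r^{\nu/2})$ up to $r=0$.
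\item[(d)] \cite[Theorem 1.3]{JMSTX} If $K=\{0\}$, $g$ is H\"older continuous and $g(0)=1$, then $V(y)=c_*|Ty|^{\frac{2m}{m-q}}(1+O(|y|^\alpha))$ for some $T\in SL(m)$ and $\alpha>0$. Here $c_*|y|^{\frac{2m}{m-q}}$ is the radial homogeneous solution for $g\equiv1$.
\item[(e)] \cite[Theorem 1.1]{JMSTX} If $N=\R^m$, $g\equiv1$ and $K$ is bounded, then $V$ is radial after a volume preserving affine change of variables. If $K$ is a point, it is the homogeneous solution in (d).
\end{enumerate}
\end{Theorem}

From now on $m=n-k$. For a closed convex function $u$ and $y\in\R^m$, define
\[
w(y,t)=\sup_x\big(y\cdot x-u(x,t)\big),\qquad M(y)=\sup_tw(y,t),\qquad S^y=\{u<y\cdot x\}.
\]
The function $w$ is convex in $y$ and concave in $t$. The function $M$ is closed and convex.

In this section, we assume that $u(0,t)\le0$ for $t$ in a compact convex set $F'\subset\R^k$ containing $B_\rho$. Then $w\ge0$ for $t\in F'$. We call $y$ \emph{admissible} if $S^y$ is a bounded open subset of $\{|t|<1/\rho\}$, possibly empty, in which $\det D^2u=f$. In that case $u-y\cdot x$ is lower semicontinuous and nonpositive in $\overline{S^y}$, and nonnegative on $\partial S^y$. So it is continuous in $\overline{S^y}$ and vanishes on $\partial S^y$, and Lemma \ref{classical} applies. If $f\equiv1$, the constants below depend only on $n$ and $\rho$. Otherwise they also depend on $f$ and on a bound for $\operatorname{diam}S^y$.

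\begin{Lemma}\label{normal}
Let $y$ be admissible and $h=M(y)>0$. Let $\Delta$ be the closed convex hull of $\{\pm x:(x,t)\in S^y\}$, let $\Delta^\circ$ be its polar body, and put $E=\frac h4\Delta^\circ$.
\begin{enumerate}
\item[(i)] We have $|\Delta|\approx h^{n/2}$, $|E|\approx h^m/|\Delta|$, and $\frac34h\le M\le\frac54h$ on $y+E$.
\item[(ii)] Let $t\in\operatorname{int}F'$. The supremum defining $w(y,t)$ is attained at a unique point $X=(x,t)\in S^y$. The function $w$ is $C^2$ near $(y,t)$, and
\begin{equation}\label{plt}
\det(-D_t^2w)=f(X)\det D_y^2w,\qquad w\approx h,\qquad-D_t^2w\approx hI.
\end{equation}
\item[(iii)] Let $f\equiv1$ and $B_1\subset T\Delta\subset B_m$, with $T$ linear. Then all derivatives of $\tilde w(z,t)=h^{-1}w(y+hT^{\top}z,t)$ are bounded at $z=0$.
\end{enumerate}
The constants in (ii) and (iii) also depend on $\dist(t,\partial F')$.
\end{Lemma}

\begin{proof}
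Put $U=u-y\cdot x$. Since $U\le0$ on $\{0\}\times F'$ and $S^y\ne\emptyset$, convexity gives $\{0\}\times F'\subset\overline{S^y}$. By John's lemma, we can choose $T$ with $B_1\subset T\Delta\subset B_m$. Let $\tilde S$ be the image of $S^y$ under $(x,t)\mapsto(Tx,t)$. It lies in $B_m\times B_{1/\rho}$. Its closure contains $\{0\}\times B_\rho$, and also $m$ points whose $x$-components have determinant at least $c$ in absolute value. Hence $|\tilde S|\ge c$, and $\tilde S$ has inradius at least $c$. It follows that $|\Delta|\approx|S^y|\approx h^{n/2}$. The estimate for $|E|$ follows from the choice of $T$.

Let $y'\in E$, so that $|y'\cdot x|\le h/4$ in $S^y$. The concave function $y'\cdot x-U$ is at most $h/4$ on $\partial S^y$ and at most $5h/4$ in $S^y$. It is at least $3h/4$ at the minimum point $(x_*,t_*)$ of $U$. So its supremum over $\R^n$ lies between $3h/4$ and $5h/4$. This proves (i).

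Let $\theta=\dist(t,\partial F')$. We can write $t$ as a convex combination of $t_*$, with weight at least $c\theta$, and a point of $F'$. By concavity, $w(y,t)\ge c\theta h$. Thus the supremum is attained in $\{U\le-c\theta h\}$, where Lemma \ref{classical} applies to $\tilde U(x,t)=h^{-1}U(T^{-1}x,t)$. By the implicit function theorem,
\[
D_y^2w=(u_{xx})^{-1},\qquad D_tw=-u_t,\qquad-D_t^2w=u_{tt}-u_{tx}(u_{xx})^{-1}u_{xt}.
\]
These formulas give the identity in \eqref{plt}. Finally, $\tilde w$ is the partial Legendre transform of $\tilde U$, and $D^2\tilde U\approx I$ at the relevant point. This gives the remaining assertions.
\end{proof}

\begin{Lemma}\label{contact}
Suppose that $M(y)=0$ and that all points near $y$ are admissible. Then $u(x,t)>y\cdot x$ whenever $x\ne0$. In particular, for $t\in F'$, the subdifferential of $w(\cdot,t)$ at $y$ is $\{0\}$.
\end{Lemma}

\begin{proof}
We have $u\ge y\cdot x$ and $u(0)=0$. If $u(X)=y\cdot x$ with $x\neq0$, then $u$ is affine on the segment $(0,X]$. For small $\eta>0$ this segment lies in $S^{y+\eta x}$, where $u$ is strictly convex. This is a contradiction. For the last assertion, $x$ is a subgradient of $w(\cdot,t)$ at $y$ if and only if $u(x,t)=y\cdot x-w(y,t)$, and $w(y,t)=0$.
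\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $N=\{\dist(\cdot,K)<\varepsilon\}$. By \eqref{steep}, for $y\in N$ the set $S^y$ is an open subset of $\Omega\setminus F$. So every $y\in N$ is admissible, with $F=\{0\}\times F'$ and $\rho$ small. Put $V=w(\cdot,0)$, and note that $K=\{M=0\}$. By \eqref{plt}, in $N\setminus K$ the function $V$ is positive and $C^2$, and
\[
\det D^2V\approx M^k\approx V^k.
\]
By Lemma \ref{contact}, the Monge--Amp\`ere measure of $V$ vanishes on $K$. Hence $V$ solves \eqref{obs} in $N$ with $q=k<m$. Since $0\in K$, Theorem \ref{known}(b) completes the proof.
\end{proof}

\section{Estimates up to the endpoints of a segment}\label{S3}

In the rest of the paper, $k=1$, $m=n-1$ and $f\equiv1$. We take $F'=[-1,1]$ and $\rho=1/2$, and put $p^\pm=(0,\pm1)$. Constants depend only on $n$ unless stated otherwise.

The first lemma bounds the slope of $w$ at the endpoints. It is a variant of the nondegeneracy estimate of Savin \cite[Lemma 3.2]{S}.

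\begin{Lemma}\label{slope}
There is $A=A(n)\ge1$ with the following property. Let $u$ be closed and convex with $u(p^\pm)=0$, and let $y,h,E$ be as in Lemma \ref{normal}. Let $G\subset\{|t|<1+1/A\}$ be an open set in which $\det D^2u=1$. Suppose that, for every $(y',s)\notin\partial u(p^+)$ in
\[
Q=\big(y+\tfrac12E\big)\times(0,2Ah),
\]
the function $u-y'\cdot x-st$ attains its minimum in $G$. Then $(y,Ah)\in\partial u(p^+)$. The symmetric statement holds at $p^-$.
\end{Lemma}

\begin{proof}
Suppose not. The set $Q$ is symmetric about $(y,Ah)$, and $\partial u(p^+)$ is convex. So at least half of $Q$ lies outside $\partial u(p^+)$. Let $(y',s)$ be such a point, and let $X\in G$ be a minimum point. Comparing with the value at $p^+$, we get
\begin{equation}\label{below}
u(X)<y'\cdot x+s(t-1).
\end{equation}
The right-hand side is at most $y'\cdot x+2h$. Hence, for every $y''\in\frac12E$,
\[
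y''\cdot x\le M(y'+y'')+2h\le4h,
\]
that is, $x\in32\Delta$. Thus half of $Q$ is covered by the subgradients of $u$ on $G\cap(32\Delta\times(-2,2))$. By the equation, $Ah|E|\le C|\Delta|$. Lemma \ref{normal}(i) now gives $Ah^n\le C|\Delta|^2\le Ch^n$, which is false for large $A$.
\end{proof}

The following class contains both the local and the global solutions that we consider.

\begin{Definition}
For $h_0\in(0,\infty]$, let $\E(h_0)$ be the class of closed convex functions $u$ such that:
\begin{enumerate}
\item[i)] $u(p^\pm)=0$, and $u=+\infty$ for $|t|>1$;
\item[ii)] $N=\{M<h_0\}$ is open and nonempty;
\item[iii)] every $y\in N$ is admissible.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{HtoE}
Under the assumptions of Theorem \ref{T3}, if $M(y)$ is small then
\begin{equation}\label{poles}
(y,\pm AM(y))\in\partial u(p^\pm).
\end{equation}
If $u$ is redefined to be $+\infty$ for $|t|>1$, then $u\in\E(h_0)$ for some $h_0>0$.
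\end{Lemma}

\begin{proof}
The constants in this proof may depend on $u$ and $\Omega$. Let $G_0$ be the $\eta$-neighborhood of $F$, with $\eta<1/A$. If $\eta$ is small, then
\begin{equation}\label{transv}
t-1\le C|x|\quad\text{on }\partial\Omega\cap G_0.
\end{equation}
Indeed, if $p^+\in\Omega$, then $t<1$ on this set. If $p^+\in\partial\Omega$, we use a supporting hyperplane of $\Omega$ at $p^+$, which is transversal to $F$ because $0\in\Omega$.

By Lemma \ref{contact} and the definition of $F$, we have $u>y\cdot x$ outside $F$ for all $y\in K$. By compactness, $\{u\le y'\cdot x+st\}\subset G_0$ whenever $(y',s)$ is close to $K\times\{0\}$. The sets $\{M<h\}$ shrink to $K$ as $h\to0$. So if $h=M(y)>0$ is small, then $y$ is admissible with $\rho=1/2$, and the set $Q$ of Lemma \ref{slope} is close to $K\times\{0\}$.

Let $(y',s)\in Q\setminus\partial u(p^+)$, and let $X$ minimize $u-y'\cdot x-st$. Then $X\in G_0$, and \eqref{below} holds. Hence $X\notin F$. By \eqref{steep} and \eqref{transv}, on $\partial\Omega\cap G_0$ we have
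\[
u\ge y'\cdot x+\tfrac\varepsilon2|x|\ge y'\cdot x+s(t-1),
\]
so $X\notin\partial\Omega$. Lemma \ref{slope}, with $G=(G_0\cap\Omega)\setminus F$, gives \eqref{poles} at $p^+$. The proof at $p^-$ is the same, and the case $M(y)=0$ is trivial.

By \eqref{poles}, $S^y\subset\{|t|<1\}$ when $M(y)$ is small. So the redefinition of $u$ changes neither $S^y$ nor $M(y)$ for these $y$. Since the new function $M$ is convex, its small sublevel sets are also unchanged. This proves the lemma.
\end{proof}

Now fix $u\in\E(h_0)$, and let
\[
\mathcal R=\{(y,t):\ 0<M(y)<h_0/2,\ |t|<1\}.
\]
By Lemma \ref{normal}, each $(y,t)\in\mathcal R$ corresponds to a point $X=(x,t)\in S^y$ with $u_x(X)=y$. This correspondence is a local diffeomorphism, and we use both sets of coordinates. For functions other than $u$, a subscript $t$ denotes the derivative at fixed $y$. Put
\[
s=u_t=-w_t,\quad v=X\cdot Du-u=w+ts,\quad\xi=\frac sw,\quad\delta=1-|t|,\quad H=-\delta^2w_{tt}.
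\]
Since $u(p^\pm)=0$, we have $v\ge|s|$ and $w\ge0$ at every point of $S^y$.

Let $(u^{ij})=(D^2u)^{-1}$. In the variables $X$, define $La=u^{ij}a_{ij}$ and $\langle da,db\rangle=u^{ij}a_ib_j$, and let $|da|$ be the corresponding norm. We have $\langle dt,dy_i\rangle=0$ and $\langle dt,ds\rangle=1$. Therefore
\begin{equation}\label{dt}
\langle dt,da\rangle=a_t|dt|^2\quad\text{for every function }a,\qquad|dt|^2=\frac{\delta^2}{H}.
\end{equation}
Differentiating \eqref{MA}, we find
\begin{equation}\label{Lid}
Lt=Ls=Ly_i=0,\qquad Lv=n,\qquad Lw=L(v-ts)=n-2.
\end{equation}
Finally, put $\Xi=-\phi'/\phi$. Then
\begin{equation}\label{Xi}
\Xi'=\phi^{n-2}+\Xi^2,\qquad\Xi''=2\Xi\,\Xi'-(n-2)\Xi\,(\Xi'-\Xi^2).
\end{equation}
Thus $\Xi:(-1,1)\to\R$ is an odd increasing diffeomorphism with $\Xi'\approx\delta^{-2}$, and $\Xi(t)=1/\delta+O(1)$ for $t>0$.

\begin{Lemma}\label{apriori}
In $\mathcal R$ we have
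\begin{equation}\label{size}
\tfrac12\delta M\le w\le A\delta M,\qquad v\approx M,\qquad H\le C\delta^2M,\qquad|\xi-\Xi(t)|\le C.
\end{equation}
If $\Phi\ge0$ in $S^y$ and $L\Phi$ is a constant in $[0,n]$, then at the point $X$,
\begin{equation}\label{grad}
|d\Phi|\le C(\Phi+H)H^{-1/2}.
\end{equation}
In particular,
\begin{equation}\label{grad2}
|d\log w|+|d\log v|+M^{-1}|ds|\le CH^{-1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
Suppose first only that $0<M(y)<\frac45h_0$. Then $y+E\subset N$. In the notation of Lemma \ref{slope}, if $(y',s)\in Q\setminus\partial u(p^+)$, then the set where \eqref{below} holds is nonempty and lies in $S^{y'}$. So the lemma applies, with $G$ the union of the sets $S^{y'}$, $y'\in y+E$. This gives $w\le A\delta M$.

Concavity in $t$ gives $w\ge\frac12\delta M$ and $|s|\le w/\delta\le AM$. Hence $v\le(A+1)M$. Also,
\[
v=\max_{t'}\big(w(y,t')+st'\big)\ge\max\{|s|,M-|s|\}\ge M/2.
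\]

Put $\delta_0=1/(2A)$, and suppose that $\delta\ge\delta_0$. Then $H\approx M$ by \eqref{plt}, and $|\xi|\le1/\delta_0$. So \eqref{size} holds. After the normalization of $S^y$, the operator $ML$ is uniformly elliptic with smooth coefficients in a ball of fixed radius around $X$. The Harnack inequality and the interior gradient estimate give \eqref{grad}.

By symmetry, it remains to consider $t>1-\delta_0$. Then $w(y,t')\le M/2$ for $t'\ge t$, so $s>0$. Consider the section
\[
\Sigma=\{(x',t'):\ u(x',t')<y\cdot x'+s(t'-1)\}\subset S^y.
\]
The function $u-y\cdot x'-s(t'-1)$ vanishes on $\partial\Sigma$ and at $p^+$. Its minimum is attained at $X$ and equals $-H_1$, where $H_1=w-s\delta$. This number is positive because $w(y,\cdot)$ is strictly concave.

We apply Lemma \ref{classical} in $\Sigma$. After normalization, $X$ is at a fixed distance from the boundary. Since $\sup_\Sigma t'=1$, this gives $\osc_\Sigma t'\approx\delta$. The bounds on the normalized Hessian then give $|dt|^2\approx\delta^2/H_1$, that is, $H\approx H_1$. As before, \eqref{grad} follows.

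To bound $H_1$, let $(x',t')\in S^y$ and $y'\in E$. We have $M(y+y')\le\frac54M(y)<\frac45h_0$, and hence
\[
y'\cdot x'<w(y+y',t')\le\tfrac54AM(y)(1-t').
\]
Thus $x'\in5A(1-t')\Delta$. Since $1-t'\le C\delta$ in $\Sigma$, we obtain
\[
H_1^{n/2}\le C|\Sigma|\le C\delta^n|\Delta|\le C\delta^nM^{n/2}.
\]
So $H_1\le C\delta^2M$, and
\[
\xi=\frac1\delta-\frac{H_1}{\delta w}=\frac1\delta+O(1)=\Xi(t)+O(1).
\]
This proves \eqref{size}. Finally, \eqref{grad2} follows from \eqref{grad}, applied to $w$, $v$ and $v-s$, because $H\le Cw\le CM$.
\end{proof}

\section{Separation of variables}\label{S4}

For $u\in\E(h_0)$, put $V=w(\cdot,0)/\phi(0)$. By \eqref{plt} and Lemma \ref{contact},
\begin{equation}\label{Veq}
\det D^2V=gV\quad\text{in }N,\qquad g(y)=\frac{-w_{tt}(y,0)}{\phi(0)^{n-2}\,w(y,0)}\quad\text{where }V>0.
\end{equation}
We set $g=1$ where $V=0$.

\begin{Theorem}\label{sep}
There are $\sigma,C>0$, depending only on $n$, with the following property. If $u\in\E(h_0)$, $0<M(y)<h_1<h_0/2$ and $|t|<1$, then
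\[
\Big|\frac{w(y,t)}{\phi(t)V(y)}-1\Big|+|g(y)-1|\le C\Big(\frac{M(y)}{h_1}\Big)^{\sigma}.
\]
In particular, if $h_0=\infty$, then $w=\phi V$ and $g\equiv1$ for $y\in N$.
\end{Theorem}

The proof is a maximum principle for the function $\psi$ defined by
\[
\Xi(\tau)=\xi,\qquad\psi=\tau-t.
\]
Since $\xi=-w_t/w$, the variables separate exactly when $\psi\equiv0$. By \eqref{size},
\begin{equation}\label{psi}
1-|\tau|\approx\delta,\qquad|\psi|\approx\delta^2|\xi-\Xi(t)|\le C\delta^2.
\end{equation}

\begin{Lemma}\label{phase}
In $\mathcal R$ we have $\LL\psi:=L\psi+\langle\beta,d\psi\rangle=0$, where
\[
\beta=\frac{\Xi''(\tau)}{\Xi'(\tau)}\,(dt+d\tau)+2\,d\log w+(n-2)\,\xi\,dt.
\]
Moreover, $|\beta|\le CH^{-1/2}$, and the function $b=\langle\beta,dt\rangle/|dt|^2$ satisfies $b\operatorname{sgn}t\ge-C_1$ for some $C_1=C_1(n)\ge1$.
\end{Lemma}

\begin{proof}
Since $s=\xi w$, the identities \eqref{Lid} give
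\[
L\xi+2\langle d\log w,d\xi\rangle+(n-2)\frac\xi w=0.
\]
By \eqref{dt},
\[
\langle d\log w,dt\rangle=-\xi|dt|^2,\qquad\langle dt,d\xi\rangle=\frac1w+\xi^2|dt|^2.
\]
We use the last identity to eliminate $1/w$, and substitute $\xi=\Xi(\tau)$. With $\Xi$ and its derivatives evaluated at $\tau$, we obtain
\[
\Xi'L\tau+\Xi''|d\tau|^2+2\Xi'\langle d\log w,d\tau\rangle+(n-2)\Xi\big(\Xi'\langle dt,d\tau\rangle-\Xi^2|dt|^2\big)=0.
\]
On the other hand, $Lt=0$ and the second equation in \eqref{Xi} give
\[
\Xi'Lt+\Xi''|dt|^2+2\Xi'\langle d\log w,dt\rangle+(n-2)\Xi\big(\Xi'|dt|^2-\Xi^2|dt|^2\big)=0.
\]
Subtracting and dividing by $\Xi'$, we get $\LL\psi=0$.

Next, $d\xi=w^{-1}ds-\xi\,d\log w$. By Lemma \ref{apriori}, $|d\xi|\le C\delta^{-1}H^{-1/2}$, and so $|d\tau|\le C\delta H^{-1/2}$. We also have $|dt|=\delta H^{-1/2}$ and $|\xi|+|\Xi''(\tau)/\Xi'(\tau)|\le C/\delta$. This proves the bound on $\beta$, and it shows that $|b|\le C/\delta$.

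It remains to find the sign of $b$ for small $\delta$. By \eqref{dt} and \eqref{Xi},
\[
b=\frac{\Xi''(\tau)}{\Xi'(\tau)}(1+\tau_t)+(n-4)\xi,\qquad\frac{\Xi''(\tau)}{\Xi'(\tau)}=\Big(2-(n-2)\frac{\phi(\tau)^{n-2}}{\Xi'(\tau)}\Big)\xi.
\]
Here $\tau_t>0$, because $\xi_t=\xi^2-w_{tt}/w>0$. If $\delta$ is smaller than a dimensional constant, then $\xi$ has the sign of $t$, and the last bracket is at least $3/2$. Then $b\operatorname{sgn}t\ge(n-\frac52)|\xi|>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
We work in $\mathcal R_1=\{0<M<h_1,\ |t|<1\}$. Put
\[
\chi(t)=\cosh(2C_1)-\cosh(2C_1t),\qquad\zeta=\sqrt\chi.
\]
Then $\chi\approx\delta$, and Lemma \ref{phase} gives $\chi''+b\chi'\le-2C_1^2\cosh(2C_1t)$. Therefore
\[
\frac{\LL\zeta}{\zeta}=\Big(\frac{\chi''+b\chi'}{2\chi}-\frac{(\chi')^2}{4\chi^2}\Big)|dt|^2\le-\frac c{\delta^2}|dt|^2=-\frac cH,\qquad|d\log\zeta|\le CH^{-1/2}.
\]

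Since $\mathcal R_1$ may be unbounded, we need one more function. Fix a point $X_0$ near which $u$ is finite, and put
\[
v_1=v-X_0\cdot Du+u(X_0)+h_1.
\]
By convexity, $v_1\ge h_1$, and $v_1\to\infty$ as $|y|\to\infty$. Also $Lv_1=n$. By Lemma \ref{apriori}, both $\Phi=v$ and $\Phi=v_1$ satisfy $H\le C\Phi$ and $|d\log\Phi|\le CH^{-1/2}$ in $\mathcal R_1$. Hence, for $|\mu|\le1$,
\[
\frac{\LL(\Phi^\mu\zeta)}{\Phi^\mu\zeta}=\frac{\LL\zeta}{\zeta}+\mu\Big(\frac n\Phi+\langle\beta+2\,d\log\zeta,d\log\Phi\rangle+(\mu-1)|d\log\Phi|^2\Big)\le\frac{-c+C|\mu|}{H}.
\]
Fix $\mu=\mu(n)>0$ so small that the right-hand side is negative. For $\epsilon>0$, the function
\[
\Psi=\big((v/h_1)^\mu+\epsilon v^{-\mu}+\epsilon v_1^\mu\big)\zeta
\]
is positive and satisfies $\LL\Psi<0$.

By \eqref{psi}, $|\psi|\le C\delta^{3/2}\zeta$. So $|\psi|/\Psi$ tends to zero uniformly as $M\to0$, as $|y|\to\infty$, and as $\delta\to0$. On $\{M=h_1\}$ it is at most $C$. Since $\LL\psi=0>\LL\Psi$, neither $\psi/\Psi$ nor $-\psi/\Psi$ has a positive interior maximum. Thus $|\psi|\le C\Psi$. Letting $\epsilon\to0$, we obtain
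\[
|\psi|\le C\eta\,\delta^{1/2},\qquad\text{where }\eta=(M/h_1)^\mu.
\]

Together with \eqref{psi}, this gives $|\xi-\Xi(t)|\le C\min\{1,\eta\delta^{-3/2}\}$. Integrating in $t$,
\[
\Big|\log\frac{w(y,t)}{\phi(t)V(y)}\Big|=\Big|\int_0^t\big(\xi(y,t')-\Xi(t')\big)\,dt'\Big|\le C\eta^{2/3}.
\]
For $|t|\le1/2$ we have $|\xi-\Xi|\le C\eta$, and $|\xi_{tt}|\le C$ by Lemma \ref{normal}(iii). By interpolation, $|\xi_t-\Xi'|\le C\eta^{1/2}$ at $t=0$. Since
\[
g=\frac{\xi_t-\xi^2}{\Xi'-\Xi^2}\bigg|_{t=0},
\]
we conclude that $|g-1|\le C\eta^{1/2}$. The theorem follows with $\sigma=\mu/2$. If $h_0=\infty$, we let $h_1\to\infty$.
\end{proof}

\section{Classification and asymptotics}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
Replace $u$ by its closed convex extension to $\R^n$. After a change of variables $x\mapsto x+a+ta'$ and the subtraction of an affine function of $t$, we have $u(p^\pm)=0$, and $u=+\infty$ at all other points with $|t|\ge1$.

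We claim that $u\in\E(\infty)$. The set $N=\{M<\infty\}$ is nonempty, because $u$ has a supporting affine function. Let $y\in N$. The convex open set $\{u<y\cdot x+1\}\cap\{|t|<1\}$ is nonempty, and $u-y\cdot x$ has oscillation at most $M(y)+1$ in it. By Lemma \ref{classical}(i) it has finite volume, so it is bounded. Hence $y$ is admissible. By convexity we also get $u-y\cdot x\ge c|x|-C$ for some $c,C>0$ depending on $u$ and $y$. So $M$ is finite near $y$, which proves the claim.

By Theorem \ref{sep}, $w=\phi V$ and $\det D^2V=V$ in $N$. In particular, $V=M/\phi(0)$ there. Since $u$ is finite near the origin, $M$ is coercive. So the sets $K_h=\{V\le h\}$ are compact subsets of $N$.

We next show that $N=\R^m$. In this paragraph the constants may depend on $V$. Fix $h_*>\min V$ and a simplex containing $K_{h_*}$, and let $h\ge2h_*$. Outside the simplex, the interior of $K_h$ is covered by $m+1$ convex open sets on which $0<V\le h$. By Theorem \ref{known}(a), $|K_h|\le Ch^{(m-1)/2}$. Let $T$ be an affine map with $B_1\subset TK_h\subset B_m$. Aleksandrov's maximum principle \cite{F} gives, for $y\in K_{h/2}$,
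\[
(h/2)^m\le C\dist(Ty,\partial(TK_h))\,|K_h|\int_{K_h}V\le Ch^m\dist(Ty,\partial(TK_h)).
\]
The linear part of $T$ is bounded independently of $h$, because $K_h$ contains a fixed ball. Hence $K_{h/2}+B_c\subset K_h$, with $c$ independent of $h$. Iterating, we find $N=\R^m$.

By Theorem \ref{known}(e), $V(y)=V_0(T(y-y_0))$, where $|\det T|=1$ and $V_0$ is a radial solution. Taking the Legendre transform of $w=\phi V$ in $y$, we get
\[
u(x,t)=y_0\cdot x+\phi(t)\,V_0^*\big(T^{-\top}x/\phi(t)\big).
\]
If $V_0>0$, then every point of the slab lies in some $S^y$, so $u$ is smooth. If $\{V_0=0\}$ is a ball, then $V_0^*$ has a conical point at the origin. If $\{V_0=0\}$ is a point, then $V_0$ is homogeneous of degree $\frac{2(n-1)}{n-2}$, so $V_0^*(z)=a|z|^{2-2/n}$. The equation
\[
(z\cdot DV_0^*-V_0^*)\det D^2V_0^*=1
\]
gives $a=c_n$, and we obtain \eqref{pog}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
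The constants in this proof may depend on $u$. By Lemma \ref{HtoE} and Theorem \ref{sep}, the function $V$ solves \eqref{Veq} near $K=\{V=0\}$. Moreover, near $K$,
\begin{equation}\label{close}
|g-1|\le CV^\sigma,\qquad|w(\cdot,t)/\phi(t)-V|\le CV^{1+\sigma}\quad\text{for all }|t|<1.
\end{equation}

We first show that $g$ is H\"older continuous. Since $\Omega$ is bounded, $V$ is Lipschitz, and the maps $T^{-1}$ in Lemma \ref{normal}(iii) are uniformly bounded. That lemma then gives $|Dg|\le C/V$ where $V>0$. Let $y,y'$ be close to $K$, with $h=V(y)\ge V(y')$ and $h>0$. If $|y-y'|\le h^{1+\sigma}$, then $V\approx h$ on the segment joining them, so $|g(y)-g(y')|\le C|y-y'|/h$. Otherwise we use $|g(y)-g(y')|\le Ch^\sigma$. In both cases,
\[
|g(y)-g(y')|\le C|y-y'|^{\frac{\sigma}{1+\sigma}}.
\]

We can now apply Theorem \ref{known}(b), (c) and (d) with $m=n-1$ and $q=1$. Either $K=\{0\}$, or $K$ is a uniformly convex $C^{2,\alpha}$ body. Near $K$,
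\begin{equation}\label{growth}
V\approx\dist(\cdot,K)^\gamma,\qquad\gamma=\begin{cases}\frac{2(n-1)}{n-2}&\text{if }K=\{0\},\\[2pt]\frac n{n-2}&\text{otherwise.}\end{cases}
\end{equation}
The conjugate exponent $\gamma'=\gamma/(\gamma-1)$ equals $2-\frac2n$ in the first case and $\frac n2$ in the second.

Next, we compare $u$ with \eqref{ansatz}. Fix $t$, and put $W=w(\cdot,t)/\phi(t)$ and $z=x/\phi(t)$. Then $u(x,t)=\phi(t)W^*(z)$. By \eqref{close} and convexity, $V$ and $W$ are at least $c\dist(\cdot,K)$ outside a fixed small neighborhood of $K$. So for small $|z|$, the suprema defining $V^*(z)$ and $W^*(z)$ are attained in that neighborhood. Both suprema are at least $h_K(z)$. Hence, at either maximum point $y$,
\[
V(y)\le C|z|\dist(y,K).
\]
By \eqref{growth}, this gives $V(y)\le C|z|^{\gamma'}$. Then \eqref{close} gives
\begin{equation}\label{compare}
\big|u(x,t)/\phi(t)-V^*(z)\big|\le C|z|^{\gamma'(1+\sigma)}\qquad\text{for }|z|<c.
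\end{equation}
If $z\ne0$, the maximum point $y$ for $W^*(z)$ is not in $K$, by Lemma \ref{contact}. Hence $(x,t)\in S^y$, and $u$ is smooth near $(x,t)$.

It remains to expand $V^*$ at the origin. If $K=\{0\}$, Theorem \ref{known}(d) gives
\[
V^*(z)=c_n|Tz|^{2-2/n}\big(1+O(|z|^\alpha)\big)
\]
for some $\alpha>0$ and some $T$ with $|\det T|=1$. With \eqref{compare}, this proves (i).

In the other case, let $\nu=\frac{n-2}2$ and $\omega=V^*(r\theta)/r$. By Theorem \ref{known}(c), $\omega$ is a $C^{2,\alpha}$ function of $(\theta,r^{\nu/2})$. Its first derivative in the second variable vanishes at $r=0$, and
\[
\omega=h_K(\theta)+a(\theta)r^\nu\big(1+O(r^{\nu\alpha/2})\big),\qquad a>0.
\]
To find $a$, we write $D^2V^*$ in polar coordinates. As $r\to0$, the tangential block is $r^{-1}(\nabla^2h_K+h_KI+o(1))$, the radial entry is $\nu(\nu+1)ar^{\nu-1}(1+o(1))$, and the mixed entries are $o(r^{\nu/2-1})$. Also,
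\[
V(DV^*)=r^2\partial_r\omega=\nu ar^{\nu+1}(1+o(1)).
\]
We have $\det(\nabla^2h_K+h_KI)=1/\kappa$ and $2\nu=m-1$. Letting $r\to0$ in the equation $V(DV^*)\det D^2V^*=1/g(DV^*)$, we obtain $\nu^2(\nu+1)a^2=\kappa$. Thus
\[
a=\frac2{n-2}\sqrt{\frac{2\kappa}n}.
\]
With \eqref{compare}, this proves (ii), after decreasing $\alpha$.
\end{proof}

\section{An application to solutions with point masses}\label{S6}

\begin{proof}[Proof of Corollary \ref{C4}]
We have $\det D^2u\ge1$ in $\R^n$. Let $\ell$ be a supporting affine function of $u$, and let $F=\{u=\ell\}$. By Lemma \ref{classical}(i), the set $\{u<\ell+1\}$ has finite volume, so $F$ is compact. Suppose that $F$ is not a point. By Caffarelli's localization theorem \cite{C1}, its extreme points lie in $Z$. Moreover, $\dim F<n/2$; see \cite{C3,M1}. Under either of our hypotheses, $F$ is therefore a segment with endpoints in $Z$. There are finitely many such segments.

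At a point outside $Z$ and these segments, small sections of $u$ avoid $Z$, and $u$ is smooth by Lemma \ref{classical}.

Each segment $F$ is a maximal convex set on which $u$ is affine. Indeed, a larger one would lie in a contact set, and so would be a longer segment, on which $u=\ell$. Subtract $\ell$, and make a volume preserving affine change of variables taking $F$ to $\{0\}\times[-1,1]$. For every $y\in K$, maximality gives $\{u=y\cdot x\}=F$. Hence $u>h_K$ outside $F$. So (H) holds in a small convex neighborhood $\Omega$ of $F$, and Theorem \ref{T3} applies.
\end{proof}

The sets $\partial u(p^\pm)$ are the two coincidence sets of the Legendre transform of $u$ that meet along $K\times\{0\}$. The last proposition gives their order of contact.

\begin{Proposition}\label{vertex}
Under the assumptions of Theorem \ref{T3}, let
\[
\Gamma(y)=\min\{s:\ (y,s)\in\partial u(p^+)\}.
\]
Then $\Gamma\approx\dist(\cdot,K)^\gamma$ near $K$, with $\gamma$ as in \eqref{growth} and with constants depending on $u$. In case (ii) of Theorem \ref{T3}, the boundary of $\partial u(p^+)$ is not $C^3$ if $n=3$, and is not $C^2$ if $n\ge4$. The same holds at $p^-$.
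\end{Proposition}

\begin{proof}
If $(y,s)\in\partial u(p^+)$, then $w(y,t)\le s(1-t)$. Taking $t=0$ gives $s\ge M(y)/2$. On the other hand, $\Gamma\le AM$ by \eqref{poles}. Since $M\approx V$, the first assertion follows from \eqref{growth}.

In case (ii), $\Gamma$ vanishes in the interior of $K$. If $\Gamma$ were $C^j$ near a point of $\partial K$, it would vanish there to order greater than $j$. This contradicts the lower bound whenever $j\ge\frac n{n-2}$.
\end{proof}

\end{document}
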